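\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,paralist}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\val}{\operatorname{val}}\newcommand{\cost}{\operatorname{cost}}
\newcommand{\wt}{\operatorname{wt}}\newcommand{\supp}{\operatorname{supp}}
\newcommand{\poly}{\operatorname{poly}}\newcommand{\bG}{\mathbf G}\newcommand{\bm}{\mathbf m}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{\textbf{Inapproximability of Finding Short Vectors\\ in Power-of-Two Cyclotomic Ideals}}
\author{Claude}
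\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The security proofs for Ring-SIS and Ring-LWE start from the shortest vector problem (SVP) on ideals of rings such as $\Z[X]/(X^n+1)$, with $n$ a power of two. In the Euclidean norm, this problem was not known to be NP-hard, even in its exact form. We prove that it is NP-hard, under randomized reductions, to approximate within any constant factor. Under stronger assumptions the factor is almost polynomial. The ideals we construct are principal and come with a generator.

The proof is a deterministic polynomial-time reduction from the sparsest vector problem in a real subspace, and it preserves the gap up to a square root and an absolute constant. It builds on the approach of Bhattiprolu, Guruswami, Lee and Ren, who measure Hamming weight over the reals and use the fact that the lightest words of a tensor code have rank one. We use rank-one words as tags that identify a variable wherever it is shifted. This lets a shift-invariant lattice enforce an arbitrary linear system. The main technical ingredient simulates a module of rank three inside a single ideal.
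\end{abstract}

\section{Introduction}

Let $n$ be a power of two and let $R_n=\Z[X]/(X^n+1)$, the ring of integers of the $2n$-th cyclotomic field. Identifying a ring element with its coefficient vector turns each nonzero ideal into a lattice in $\Z^n$. The canonical embedding gives the same lattice up to rotation and scaling. For nonzero $\alpha\in R_n$, the shortest vector problem on the ideal $\alpha R_n$ asks for
\[
 \lambda_1(\alpha):=\min_{x\in R_n\setminus\{0\}}\|\alpha x\|_2 .
\]
Ideal lattices underlie efficient hash functions \cite{Mic07,LM06,PR06} and Ring-LWE \cite{LPR13}, and power-of-two cyclotomics are the most widely used rings. A basic question is whether their symmetry makes SVP easy. Our main result is that it does not.

\begin{theorem}\label{thm:main}
Given a power of two $n$, a nonzero $\alpha\in R_n$ and a rational $r>0$, consider the task of telling apart
\begin{compactenum}[]
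\item (YES) $\lambda_1(\alpha)\le r$;
\item (NO) $\lambda_1(\alpha)\ge\gamma r$.
\end{compactenum}
\smallskip
This task has no polynomial-time algorithm
\begin{compactenum}[(a)]
\item for any constant $\gamma>1$, unless $\mathsf{NP}\subseteq\mathsf{BPP}$;
\item for $\gamma=2^{\log^{1-\varepsilon}n}$ and any fixed $\varepsilon>0$, unless $\mathsf{NP}\subseteq\mathsf{BPTIME}(2^{\log^{O(1)}n})$;
\item for $\gamma=n^{c/\log\log n}$ and some fixed $c>0$, unless $\mathsf{NP}\subseteq\bigcap_{\delta>0}\mathsf{BPTIME}(2^{n^\delta})$.
\end{compactenum}
\end{theorem}

We derive this from a general reduction. Write $\|z\|_0$ for Hamming weight. An instance of the \emph{sparse vector problem} is an integer matrix $H$ with $m$ columns, an integer $s\geq1$ and a gap $\gamma\ge2$, with the promise that one of the following holds:
\begin{compactenum}[]
\item (YES) some nonzero $z\in\Z^m$ has $Hz=0$ and $\|z\|_2^2\le s$;
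\item (NO) every nonzero $z\in\R^m$ with $Hz=0$ has $\|z\|_0\ge\gamma s$.
\end{compactenum}

\begin{theorem}\label{thm:transfer}
There are an absolute constant $\eta>0$ and a deterministic polynomial-time algorithm that maps an instance $(H,s,\gamma)$ of the sparse vector problem to a triple $(n,\alpha,r)$, where $\lambda_1(\alpha)\le r$ in the (YES) case and $\lambda_1(\alpha)\ge\eta\sqrt\gamma\,r$ in the (NO) case.
\end{theorem}

Theorem~\ref{thm:main} follows by applying this to the hard instances of Bhattiprolu, Guruswami, Lee and Ren \cite{BGLR}. All randomness in the final reduction comes from those instances.

\head{Polynomial Factors.}
Since $n$ is polynomial in the input size, Theorem~\ref{thm:transfer} also gives the following.

\begin{corollary}\label{cor:poly}
Suppose that for some $\delta>0$ the sparse vector problem is NP-hard under deterministic reductions when $\gamma$ is the input size to the power $\delta$. Then for some $c>0$, approximating $\lambda_1(\alpha)$ within $n^c$ is NP-hard under deterministic reductions.
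\end{corollary}

Hair and Sahai \cite[Theorem 1.6]{HS26} recently proved deterministic NP-hardness of minimum distance over $\R$ within $m^{1-\varepsilon}$, for integer parity-check matrices. This supplies the hypothesis provided their witness is a short integer vector. The witness described in \cite[Section 2.2]{HS26} is Boolean. That property is not part of their stated theorem, and their manuscript is a preliminary draft, so we keep the corollary conditional. Theorems~\ref{thm:main} and~\ref{thm:transfer} do not use \cite{HS26}.

\head{Overview of Reduction.}
The method of \cite{BGLR} works with Hamming weight in a real tensor code. Honest solutions are rank-one words of essentially minimum weight. Any other word is bounded below by counting its nonzero rows and the weight of each row, an argument that goes back to Austrin and Khot \cite{AK14}. Linear equations can then be imposed freely on the coordinates.

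This last step fails for ideals. Multiplication by $X$ permutes the coordinates up to sign, so a constraint on one coordinate is a constraint on all of them. We therefore identify a variable by its \emph{shape}. Each variable receives tags, which are polynomials $\prod_{i=1}^t(1-Z_{i,a_i})$ with $t$ logarithmic in the input size. These are rank-one, minimum-weight words of a $t$-fold tensor code. A shift-invariant filter can suppress all tags except those of one equation and then test that equation. For soundness we extract a solution from the Taylor coefficients of a light word and count rows. We have no control over the size of these coefficients, only over their support. This is why we need a source problem that is sound against all real vectors.

The result is a quadratic form on triples of polynomials. To pass to a single polynomial, we attach a long sparse pattern to each of the three components. We then put a large weight on the frequencies where all three patterns nearly vanish, and prove that every light word is an exact sum of a few translates of the patterns or their mirror images. Finally we fold the variables into $X$ and choose $\alpha$ so that its absolute values realize the weights.

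\head{A Brief History of Structured SVP.}
Hardness of Euclidean SVP on general lattices begins with Ajtai \cite{Ajt98}. Large factors are due to Khot \cite{Kho05} and Haviv and Regev \cite{HR12}, and the factor $n^{1/2-\varepsilon}$ appears in \cite{HS26}. Micciancio \cite{Mic07} asked whether SVP is NP-hard on cyclic lattices. Wan \cite{Wan26} proved this for the exact problem, on ideals of $\Z[X]/(X^N-1)$ with $N+1$ prime. Martin \cite{Mar26} proved hardness for ideals in number rings constructed from the input.

For cyclotomic fields, Liu, Feng and Pan proved NP-hardness of the \emph{closest} vector problem on principal ideals \cite{LFP26a} and of SVP on certain modules of rank two \cite{LFP26b}. The result nearest to ours, by Feng, Liu, Luo and Pan \cite{FLLP26}, is NP-hardness of SVP on power-of-two cyclotomic ideals in the $\ell_\infty$ norm. To our knowledge, no hardness was known for the Euclidean problem on ideals of cyclotomic fields.

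Two of our tools have close precedents. Sidon sets are used in the cyclotomic reduction of \cite{LFP26a}. Viewing an ideal together with weights on its embeddings is the Arakelov viewpoint, used for Ideal-SVP in \cite{dBDPW20}.

\head{Limits of the Result.}
The norm of an ideal determines its minimum distance within a factor $\sqrt n$, by the AM--GM inequality and Minkowski's theorem (see \cite{PR07}). So the decision problem is easy at that factor. Cryptographic reductions use search problems with larger factors, and our theorem does not establish the security of any scheme. The polynomial blow-up in our reduction has a very large exponent, which we have not tried to reduce.

\section{Preliminaries and Proof Overview}

We start from the following result. The subspaces constructed in its proof are kernels of integer matrices of size polynomial in $m$.

\begin{theorem}[{\cite[Theorem 1.1]{BGLR}}]\label{thm:source}
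The sparse vector problem has no polynomial-time algorithm for constant $\gamma$, for $\gamma=2^{\log^{1-\varepsilon}m}$, or for $\gamma=m^{c/\log\log m}$ with some fixed $c>0$, under the respective assumptions of Theorem~\ref{thm:main}(a)--(c). This holds even with $z\in\{0,1\}^m$ in the (YES) case.
\end{theorem}

If $\gamma s>m$, an instance is decided by computing the rank of $H$. We assume from now on that $\gamma s\le m$.

\subsection{Shift-Invariant Forms}

Let $\T=\R/\Z$ and $e(x)=\exp(2\pi ix)$. We regard a finitely supported function $f$ on $\Z^d$ as a Laurent polynomial, and write $f(\theta)=\sum_kf_k\,e(\langle k,\theta\rangle)$ for $\theta\in\T^d$. The norms $\|\cdot\|_0,\|\cdot\|_1,\|\cdot\|_2$ refer to coefficients. Note that $\|f\|_0\le\|f\|_1\le\|f\|_2^2$ for integer $f$. The symbols $O$, $\Omega$ and $\asymp$ hide absolute constants.

\begin{definition}
A \emph{weight of rank $k$ on $\Z^d$} is a continuous map $M$ from $\T^d$ to Hermitian $k\times k$ matrices with $M(\theta)\succeq I$ and $M(-\theta)=\overline{M(\theta)}$. For a $k$-tuple $u$ of Laurent polynomials, put
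\[
 Q_M(u)=\int_{\T^d}u(\theta)^*M(\theta)u(\theta)\,d\theta .
\]
Let $\val(M)$ be the infimum of $Q_M(u)$ over nonzero $u$ with integer coefficients. A rank-one weight is \emph{$K$-tame} if it is at most $K$, is $K$-Lipschitz, and can be evaluated to within $\varepsilon$ in time $\poly(K/\varepsilon)$.
\end{definition}

The reduction has three steps, all deterministic. They are proved in Sections~\ref{sec:tags}, \ref{sec:rank} and \ref{sec:fold}.

\begin{proposition}[Subspace to Rank Three]\label{prop:three}
From $(H,s,\gamma)$ one can compute in polynomial time a polynomially bounded $K$, a rational $\Theta$, and a weight $M\preceq KI$ of rank three on $\Z^2$ whose entries are trigonometric polynomials of degree at most $K$ with rational coefficients. In the (YES) case $\val(M)\le\Theta$, and in the (NO) case $\val(M)\ge\gamma\Theta/4$.
\end{proposition}

\begin{proposition}[Rank Three to Rank One]\label{prop:one}
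From such a weight $M$ one can compute in polynomial time an integer $N$ and a $\poly(K)$-tame weight $w$ on $\Z^7$ with $\val(w)\asymp N\val(M)$.
\end{proposition}

\begin{proposition}[Rank One to Ideal]\label{prop:fold}
From a $K$-tame weight $w$ on $\Z^7$ one can compute in time $\poly(K)$ a power of two $n$ and a nonzero $\alpha\in R_n$ with $\lambda_1(\alpha)^2\asymp n^4\val(w)$.
\end{proposition}

Composing them gives $\lambda_1(\alpha)^2\asymp n^4N\val(M)$. Taking $r\asymp n^2\sqrt{N\Theta}$ with a large enough constant proves Theorem~\ref{thm:transfer}. Theorem~\ref{thm:main} then follows from Theorem~\ref{thm:source} after adjusting $\varepsilon$ and $c$.

\subsection{Three-Colored Equations}

The following normal form is routine and is proved in Appendix~\ref{app:color}.

\begin{lemma}\label{lem:color}
From $(H,s,\gamma)$ one can compute in polynomial time a homogeneous linear system with at most $m_0$ variables and at most $m_0$ equations, and numbers $s_0\le D\le m_0$ with $D=\gamma s_0/2$, such that:
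\begin{compactenum}[(i)]
\item each variable has a color in $\{1,2,3\}$ and occurs in some equation;
\item each equation has the form $\sum_{c\in C}\beta_cz_{u_c}=0$, where $C\subseteq\{1,2,3\}$, the variable $u_c$ has color $c$, and $\beta_c\in\{\pm1,\pm2\}$;
\item in the (YES) case there is a nonzero integer solution with $\|z\|_2^2\le s_0$, and in the (NO) case every nonzero real solution has $\|z\|_0\ge D$.
\end{compactenum}
\end{lemma}

\subsection{A Tensor Code and Its Rank-One Words}

Fix a prime $q$ and an integer $L\ge4$. Take variables $Z_p$ indexed by $p=(i,j)\in[t]\times\F_q$. The $q$ variables with a given $i$ form \emph{block} $i$. For a set $S$ of indices put
\[
 y_p=1-Z_p,\qquad y^S=\prod_{p\in S}y_p,\qquad A_S=\prod_{p\in S}(1+Z_p+\dots+Z_p^{L-1}).
\]
For $I\subseteq[t]$ write $A_{[I]}=A_{I\times\F_q}$. We identify a word $a\in\F_q^t$ with the index set $\{(i,a_i):i\in[t]\}$. For a polynomial $f$ in the blocks $J\subseteq[t]$, define
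\[
 \wt_J(f)=\sum_{I\subseteq J}(2/L^q)^{|I|}\,\|A_{[I]}f\|_0,\qquad \mu=2+4/L .
\]

\begin{lemma}[Distance of the Tensor Code]\label{lem:tensor}
Every nonzero real $f$ has $\wt_J(f)\ge\mu^{|J|}$. For $a\in\F_q^t$ we have $\wt_{[t]}(y^a)=\mu^t$, and all coefficients of each $A_{[I]}y^a$ lie in $\{0,\pm1\}$.
\end{lemma}

\begin{proof}
Consider a single block $i$. If $f$ has one term, or at least three, its weight is at least $3\ge\mu$. If it has two terms, the support of $A_{[\{i\}]}f$ contains the symmetric difference of two distinct translates of a cube of side $L$. That set has at least $2L^{q-1}$ points, so the weight is at least $\mu$. Equality holds for $f=y_p$, since $y_p(1+\dots+Z_p^{L-1})=1-Z_p^L$.

In general, $(A_{[I]}f)_{I\subseteq J}$ is a word in the tensor product of the single-block codes $f\mapsto(f,A_{[\{i\}]}f)$, and the coordinate weights multiply. View a nonzero word as a matrix whose rows are indexed by the coordinates of the first factor. A nonzero column shows that the nonzero rows have total coordinate weight at least $\mu$. By induction, each nonzero row has weight at least $\mu^{|J|-1}$. The claims about $y^a$ follow because it is a product over blocks.
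\end{proof}

The next bound is the multivariate form of a classical lemma of Haj\'os.

\begin{lemma}\label{lem:leading}
Expand a nonzero polynomial $f(Z)$ in the variables $y_p$, and let $y^\nu$ be its lexicographically least monomial. Then $f$ has at least $\prod_p(\nu_p+1)$ terms as a polynomial in $Z$.
\end{lemma}

\begin{proof}
Number the variables in the lexicographic order, and write $f=\sum_k f_k(Z_1)Z'^k$, where $Z'$ denotes the other variables. Each $f_k$ is divisible by $y_1^{\nu_1}$, so by a Vandermonde argument each nonzero $f_k$ has at least $\nu_1+1$ terms. The coefficient of $y_1^{\nu_1}$ in $f$ is a polynomial in $Z'$ supported on those $k$ with $f_k\ne0$. Apply induction to it.
\end{proof}

\begin{lemma}\label{lem:box}
Let $P$ be an integer Laurent polynomial. If setting $Z_p=1$ for all $p\in S$ leaves $P$ nonzero, then $\|A_SP\|_2^2\ge L^{|S|}/\|P\|_0$.
\end{lemma}

\begin{proof}
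Some monomial in the variables outside $S$ has a coefficient $P_0$ whose value at $(1,\dots,1)$ is a nonzero integer. The polynomial $A_SP_0$ has at most $L^{|S|}\|P\|_0$ terms, and their sum has absolute value at least $L^{|S|}$. Apply Cauchy--Schwarz.
\end{proof}

\section{Reduction to a Shift-Invariant Form of Rank Three}\label{sec:tags}

This section proves Proposition~\ref{prop:three}. Fix a prime $q$ between $2^{20}$ and $2^{21}$, and the constants
\[
 \Lambda=2^{2\cdot10^5},\qquad L=2^{10^5(q+13)},\qquad B=\Lambda L .
\]
For the system of Lemma~\ref{lem:color}, put $h=\lceil\log_2m_0\rceil$, $t=10^5h$ and $\rho=q^{10h}$. Then
\begin{equation}\label{eq:params}
 m_0\rho\le2^{t/400},\qquad \rho\mu^tD\le2^{1.01t},\qquad\Lambda^h=2^{2t},\qquad L^h=2^{(q+13)t}.
\end{equation}

\subsection{Tags}

The soundness proof will have to discard a few blocks. We therefore give each variable many tags, arranged as the cosets of a CSS code \cite{CS96}. The construction is in Appendix~\ref{app:tags}.

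\begin{lemma}\label{lem:tags}
In polynomial time one can assign to each variable a set of $\rho$ \emph{tags} in $\F_q^t$, with different variables receiving disjoint sets, so that:
\begin{compactenum}[(T1)]
\item distinct tags agree in at most $t/5$ positions;
\item for $E\subseteq[t]$ with $|E|\le h$ and $\sigma\in\F_q^E$, every variable has exactly $\rho q^{-|E|}$ tags that equal $\sigma$ on $E$.
\end{compactenum}
\end{lemma}

A tag $a$ inherits the color of its variable $u(a)$. Number all tags by distinct integers $o(a)\in[m_0\rho]$. We say that an index set $S$ \emph{mutes} $a$ if $|S\cap a|\ge h$.

\subsection{Reduction}

\noindent\textbf{Input.} The colored system of Lemma~\ref{lem:color}.

\head{Checks.} A \emph{word} is a triple $x=(x_1,x_2,x_3)$ of integer polynomials in the $Z_p$ and in $U^{\pm1}$, where $U$ is a new variable. A \emph{check} has a price $\omega>0$ and an output $\sum_c\Phi_cx_c$, for fixed polynomials $\Phi_c$ called its filters. Its cost is $\omega\|\sum_c\Phi_cx_c\|_2^2$. There are three kinds.
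\begin{itemize}
\item \emph{Base checks.} For each color $c$ and each $I\subseteq[t]$, the output $A_{[I]}x_c$ has price $(2/L^q)^{|I|}$.
\item \emph{Membership checks.} For each color $c$ and each $S$ that mutes all tags of color $c$, the output $A_Sx_c$ has price $2^{6t}L^{-|S|}$.
\item \emph{Equation checks.} Take an equation $\sum_{c\in C}\beta_cz_{u_c}=0$, a tag $a_c$ of each $u_c$, and put $b=\bigcup_ca_c$. For each $S$ that is disjoint from $b$ and mutes all other tags, the output
\[
 A_S\sum_{c\in C}\beta_c\,U^{-o(a_c)}\,y^{b\setminus a_c}\,x_c
\]
has price $2^{6t}L^{-|S|}$.
\end{itemize}
There are at most $2^{qt}(3+m_0\rho^3)\le2^{(q+1)t}$ checks of the last two kinds. Every filter has degree at most $L-1$ in each $Z_p$. A check \emph{avoids} $E\subseteq[t]$ if its filters involve no variable from the blocks in $E$. Let $\cost_E(x)$ be the total cost of the checks that avoid $E$.

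\head{Output Form.} Identify $\F_q$ with $\{0,\dots,q-1\}$ and substitute
\[
 Z_{i,j}=Y^{B^{q(i-1)+j}}.
\]
Each variable now corresponds to one base-$B$ digit of the exponent of $Y$. The checks act on triples of Laurent polynomials in $U$ and $Y$, and we keep the notation $\cost_E$ for them. Let
\[
 M(\theta)=\sum_{\text{checks}}\omega\,\Phi(\theta)^*\Phi(\theta),
\]
where $\Phi$ is the row of filters. Then $Q_M=\cost_\emptyset$ by Parseval's identity. The base checks with $I=\emptyset$ give $M\succeq I$. The degree and norm of $M$ are $2^{O(t)}=\poly(m_0)$. Set $\Theta=2\rho\mu^ts_0$.

\subsection{Analysis}

\noindent\textbf{Completeness.} Let $z$ be a nonzero integer solution with $\|z\|_2^2\le s_0$, and put
\[
 x_c=\sum_{a\text{ of color }c}z_{u(a)}\,U^{o(a)}y^a .
\]
All digits are $0$ or $1$, so the filters cause no carries and we may compute in the variables $Z_p$. Different tags have different powers of $U$. By Lemma~\ref{lem:tensor}, the base checks cost exactly $\rho\mu^t\|z\|_2^2$.

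In an equation check, the selected tags contribute $A_Sy^b\sum_c\beta_cz_{u_c}=0$. So in every membership or equation check only muted tags contribute. For a muted tag $a$,
\[
 \|A_Sy^a\|_2^2=2^tL^{|S\setminus a|}\le2^tL^{|S|-h}.
\]
Also $\|y^{b\setminus a_c}\|_1\le2^{2t}$ and $2\sum_a|z_{u(a)}|\le2\rho s_0\le2^{t/2}$. Hence each such output has norm at most $2^{3t}L^{(|S|-h)/2}$, and costs at most $2^{12t}L^{-h}$. By \eqref{eq:params} these checks cost at most $1$ in total. Thus $\val(M)\le\Theta$.

\head{Soundness.} An arbitrary word may cause carries between digits. We remove them by discarding blocks, and each discarded block saves a large factor.

\begin{lemma}[Removing Carries]\label{lem:slice}
For every nonzero integer triple $x$ in $U^{\pm1},Y^{\pm1}$ there are a set $E\subseteq[t]$ and a nonzero word $x^*$, in $U^{\pm1}$ and the variables $Z_p$ of the blocks outside $E$, such that $\cost_E(x^*)\le\Lambda^{-|E|}Q_M(x)$.
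\end{lemma}

\begin{proof}
The value of an exponent $k\in\Z$ in block $i$ is $\lfloor k/B^{q(i-1)}\rfloor\bmod B^q$. We process $i=1,\dots,t$ in order, starting from $E=\emptyset$ and modifying $x$. We maintain the cost inequality together with two properties of the $Y$-exponents of $x$:
\begin{compactitem}
\item in a processed block outside $E$, all their digits are at most $B-L$;
\item in a block of $E$, they all have the same value.
\end{compactitem}
A filter that avoids $E$ therefore causes no carry in any processed block.

Suppose the exponents take at least $\Lambda$ values in block $i$. Split $x$ into nonzero pieces according to this value. A check that avoids $E\cup\{i\}$ leaves the value unchanged, so its outputs on different pieces have disjoint supports. Hence $\cost_{E\cup\{i\}}$ is additive over the pieces. Keep the cheapest piece and add $i$ to $E$.

Otherwise, treat the $q$ digits of block $i$ from least to most significant. The current digit takes fewer than $\Lambda$ values modulo $B=\Lambda L$, so it misses $L$ cyclically consecutive values. Multiply $x$ by a power of $Y$ that moves this gap to the top and leaves lower digits unchanged. This changes no cost, and it preserves the number of values in block $i$.

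At the end, split $x$ according to $\lfloor k/B^{qt}\rfloor$ and keep any nonzero piece. This does not increase the cost. Read the digits outside $E$ as exponents of the $Z_p$. Since no carries occur, every check that avoids $E$ has the same cost on the resulting word $x^*$.
\end{proof}

In the (NO) case, suppose that some nonzero $x$ has $Q_M(x)<\rho\mu^tD\le2^{1.01t}$. Take $E$ and $x^*$ from the lemma. Since $\cost_E(x^*)\ge\|x^*\|_2^2\ge1$, \eqref{eq:params} gives
\[
 |E|\le h,\qquad\|x^*\|_0\le2^{1.01t}.
\]
Call an index \emph{live} if its block is outside $E$. For an index set $a$, let $\bar a$ be the indicator vector of its live indices.

\emph{Step 1: the checks hold exactly.} Let $A_SP$ be the output on $x^*$ of a membership or equation check that avoids $E$. Then $\|P\|_0\le2^{3.01t}$. If $P$ remained nonzero after setting $Z_p=1$ for $p\in S$, the check would cost at least $2^{2.99t}$ by Lemma~\ref{lem:box}. Therefore
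\begin{equation}\label{eq:exact}
 \text{every monomial of $P$, expanded in $U$ and the $y_p$, contains some $y_p$ with $p\in S$.}
\end{equation}

\emph{Step 2: finding a tag.} Choose $c_0$ and $k$ so that the coefficient $f$ of $U^k$ in $x^*_{c_0}$ is nonzero. Let $y^\nu$ be its lexicographically least monomial, and let $S_0$ be the set of live $p$ with $\nu_p=0$. By \eqref{eq:exact}, $S_0$ does not define a membership check for color $c_0$. So some tag $a$ of that color has $|a\cap S_0|<h$.

Put $\tau=\nu-\bar a$. It has fewer than $h$ negative entries. Let $j$ be the number of its positive entries. At least $t-2h$ indices of $a$ have $\nu_p\ge1$, so Lemma~\ref{lem:leading} gives
\[
 2^{t-2h}(3/2)^j\le\|f\|_0\le2^{1.01t}.
\]
Thus $j\le t/50$, and $|\supp\tau|\le t/10$.

\emph{Step 3: reading a solution.} Call a tag \emph{compatible} if it agrees with $a$ on $E$. For a compatible tag $a'$ of color $c$, let $\xi(a')$ be the coefficient of
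\[
 U^{k-o(a)+o(a')}\,y^{\tau+\bar a'}
\]
in $x^*_c$. We take it to be zero if $\tau+\bar a'$ has a negative entry. By construction $\xi(a)\ne0$.

Take any equation and any compatible tags $a_c$ for its variables. Let $S$ consist of all live indices outside $b\cup\supp\tau$. By (T1), every other tag has at least $t-h-3t/5-t/10\ge h$ indices in $S$. So $S$ defines an equation check. This check avoids $E$, because the tags $a_c$ agree on $E$.

If $\tau+\bar b$ has a negative entry, all the $\xi(a_c)$ vanish. Otherwise, the coefficient of $U^{k-o(a)}y^{\tau+\bar b}$ in the polynomial $P$ of this check is $\sum_c\beta_c\xi(a_c)$, and that monomial contains no $y_p$ with $p\in S$. In both cases, using \eqref{eq:exact},
\[
 \sum_{c\in C}\beta_c\,\xi(a_c)=0 .
\]
Every variable occurs in an equation and has compatible tags by (T2). Changing one tag at a time shows that $\xi(a')$ depends only on $u(a')$. So $\xi$ is a nonzero solution of the colored system, and it is nonzero on at least $D$ variables.

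\emph{Step 4: counting rows.} By (T2), at least $D\rho q^{-|E|}$ compatible tags have $\xi\ne0$. They correspond to distinct powers of $U$ that occur in $x^*$. By Lemma~\ref{lem:tensor} and integrality, each such power contributes at least $\mu^{t-|E|}$ to the base checks that avoid $E$. Since $\Lambda\ge q\mu$,
\[
 Q_M(x)\ge\Lambda^{|E|}\,D\rho q^{-|E|}\mu^{t-|E|}\ge\rho\mu^tD ,
\]
a contradiction. Hence $\val(M)\ge\rho\mu^tD=\gamma\Theta/4$, which proves Proposition~\ref{prop:three}.

\section{From Rank Three to Rank One}\label{sec:rank}

This section proves Proposition~\ref{prop:one}. We may assume that $K$ exceeds any given absolute constant. Put $N=K^{20}$. All $o(1)$ terms refer to $K\to\infty$.

\subsection{Preliminaries and Overview}

\noindent\textbf{Patterns.} Split $[3N]$ into three classes $I_1,I_2,I_3$ of size $N$. For integers $\varrho_i$ to be chosen, let
\[
 s_i=(i,i^2,i^3,i^4,\varrho_i)\in\Z^5,\qquad S_c=\{s_i:i\in I_c\},\qquad g_c=\sum_{i\in I_c}V^{s_i}.
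\]
Write $\bar g_c$ for the mirror image $g_c(V^{-1})$. Newton's identities give:
\begin{equation}\label{eq:sidon}
 \text{for $k\le4$, a sum of $k$ of the $s_i$ determines its multiset of summands.}
\end{equation}
We will encode a triple $u$ as $\sum_cg_cu_c$. For $\phi\in\T^5$, let $G(\phi)=N^{-1/2}(g_c(\phi))_c\in\C^3$.

\head{The Weight.} Let $\psi(x)=\max(0,1-|x|^2)$ on $\C^3$, and let $\Sigma(\theta)=M(\theta)/K$, so that $I/K\preceq\Sigma\preceq I$. Define
\[
 F_0(x)=N^6\psi(Nx),\qquad F_\theta(x)=\frac{\psi(\Sigma(\theta)^{-1/2}\,\bar x)}{\det\Sigma(\theta)},
\]
and
\begin{equation}\label{eq:w}
 w(\theta,\phi)=1+N^2F_0(G(\phi))+KF_\theta(G(\phi)).
\end{equation}
This is an even function on $\T^2\times\T^5$. It is $\poly(K)$-tame when the $\varrho_i$ are polynomially bounded. The second term forces light words to be built from the patterns, and the third reproduces $M$ on such words.

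Both $F_0$ and $F_\theta$ are supported in the unit ball. A change of variables gives
\begin{equation}\label{eq:moments}
 \int F_0=\int F_\theta=\int\psi,\qquad \int F_\theta(x)\,\bar xx^T\,dx=c_1\Sigma(\theta)
\end{equation}
for an absolute constant $c_1>0$.

\head{The Independent Model.} We first replace the $3N$ phases $e(\langle s_i,\phi\rangle)$ by independent uniform points $z_i$ on the unit circle. Let $\bG=N^{-1/2}(\sum_{i\in I_c}z_i)_c$. The following local limit estimate is proved in Appendix~\ref{app:llt}.

\begin{lemma}\label{lem:llt}
Let $f$ be a continuous function supported in the unit ball of $\C^3$. For every $\bm\in\Z^{3N}$,
\[
 \big|\E[f(\bG)z^{-\bm}]\big|=O\big(N^{-\min(\|\bm\|_1,4)/2}\big)\int|f| .
\]
If $f\ge0$, then $\E f(\bG)\asymp\int f$.
\end{lemma}

Put $t_0=\E F_0(\bG)\asymp1$. Let $\kappa=\E[F_0(\bG)z_i\bar z_j]$ for distinct $i,j$ in one class. By symmetry, $\kappa$ is real and does not depend on $i$, $j$ or the class. Since $t_0+(N-1)\kappa=\E[F_0(\bG)|\bG_1|^2]\ge0$, the lemma gives
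\begin{equation}\label{eq:kappa}
 -t_0/(N-1)\le\kappa\le O(1/N).
\end{equation}
Define
\[
 R_0(x)=F_0(x)-t_0-\kappa\sum_c(N|x_c|^2-N).
\]
The function $F_0(\bG)$ is unchanged when all $z_i$ in one class are rotated together. So its only Fourier modes with $\|\bm\|_1\le3$ are the constant and the monomials $z_i\bar z_j$ within a class. We have subtracted exactly these. Hence every Fourier coefficient of $R_0(\bG)$ is $O(N^{-2})$.

Next put $\tilde x=(x,\bar x)\in\C^6$ and define the $6\times6$ matrices
\[
 J_\theta(x)=F_\theta(x)\,\overline{\tilde x}\,\tilde x^T,\qquad W(\theta)=\E J_\theta(\bG).
\]
Rotating all $z_i$ together shows that the off-diagonal $3\times3$ blocks of $W$ vanish. Lemma~\ref{lem:llt} and \eqref{eq:moments} then give, in the positive semidefinite order,
\begin{equation}\label{eq:W}
 KW(\theta)\asymp\operatorname{diag}\big(M(\theta),M(-\theta)\big).
\end{equation}
Let $R_1,\dots,R_{36}$ be the entries of $J_\theta(x)-W(\theta)$. By Lemma~\ref{lem:llt}, every Fourier coefficient of $R_j(\theta,\bG)$, as a function of $(\theta,z)$, is $O(N^{-1/2})$.

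\subsection{Choosing the Patterns}

We now show that these bounds survive, with a small loss, when we return to the actual phases.

\begin{lemma}\label{lem:choose}
One can compute in polynomial time integers $\varrho_i\le\poly(N)$ with the following property. All Fourier coefficients of $R_0(G(\phi))$ have absolute value at most $\varepsilon_0=N^{-3/2}$. For $1\le j\le36$, all Fourier coefficients of $R_j(\theta,G(\phi))$ have absolute value at most $\varepsilon_j=N^{-1/4}$.
\end{lemma}

\begin{proof}
Put $p=100$. For a continuous function $f$ on a torus,
\begin{equation}\label{eq:energy}
 \sum_k|\hat f(k)|^p=\E\big[f(x_1)\overline{f(x_2)}\cdots f(x_{p-1})\overline{f(x_p)}\big],
\end{equation}
where $x_1,\dots,x_{p-1}$ are independent and uniform and $x_p=x_1-x_2+\dots+x_{p-1}$. Let $\Psi(\varrho)$ be the sum over $0\le j\le36$ of $\varepsilon_j^{-p}$ times the quantity \eqref{eq:energy} for $f=R_j(\theta,G(\phi))$. It suffices to find $\varrho$ with $\Psi(\varrho)\le1$.

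Consider the same sum in the independent model. There each $R_j$ is bounded by $N^7$, and its Fourier coefficients are at most $\varepsilon_jN^{-1/5}$. By Parseval's identity, each of the $37$ terms is at most $\varepsilon_j^{-2}N^{14-98/5}=o(1)$.

Now choose the $\varrho_i$ independently and uniformly from $[b]$. In \eqref{eq:energy} write $x_\ell=(\theta_\ell,\phi_\ell)$. Given these points, the vectors
\[
 v_i=(\langle s_i,\phi_\ell\rangle)_{\ell<p}\in\T^{p-1},\qquad i\in[3N],
\]
are independent. The integrand is a function of the $\theta_\ell$ and the $v_i$, and its size and Lipschitz constant are $N^{O(1)}$. Making the $v_i$ uniform gives the independent model.

For fixed $i$, the $b$ possible values of $v_i$ have the form $v+\varrho v'$ with $\varrho\in[b]$. Over the choice of the $\phi_\ell$, the vectors $v$ and $v'$ are independent and uniform. So the $b$ values are uniform and pairwise independent. Partition $\T^{p-1}$ into $J^{p-1}$ equal cubes. The fraction of the $b$ values in a given cube has variance at most $J^{-(p-1)}/b$. Hence the distribution of the cube containing $v_i$ has expected total variation distance at most $(J^{p-1}/b)^{1/2}$ from uniform. Coupling each $v_i$ with a uniform vector shows that $\E\Psi$ differs from its value in the independent model by at most
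\[
 N^{O(1)}\big(1/J+(J^{p-1}/b)^{1/2}\big).
\]
Taking first $J$ and then $b$ to be large fixed powers of $N$ gives $\E\Psi\le1/2$.

Finally, fix $\varrho_1,\varrho_2,\dots$ by the method of conditional expectations. It suffices to compute each conditional expectation to within $1/(100N)$. The integral \eqref{eq:energy} has constant dimension and an $N^{O(1)}$-Lipschitz integrand, so it can be replaced by an average over a grid of polynomial size. At a grid point, the integrand depends on $\varrho$ only through $(G(\phi_\ell))_{\ell\le p}\in\C^{3p}$. This vector is a sum of $3N$ independent terms, each taking at most $b$ values. Round the terms to a grid of mesh $N^{-O(1)}$, and compute the distribution of their sum by repeated convolution. The dimension is constant, so this takes polynomial time. The quantities $t_0$, $\kappa$ and $W(\theta)$ are approximated in the same way.
\end{proof}

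Fix these $\varrho_i$ from now on.

\subsection{Light Words Are Sums of Patterns}

A \emph{line} is a set $v+S_c$ or $v-S_c$ in $\Z^5$. Its indicator function is $V^vg_c$ or $V^v\bar g_c$. By \eqref{eq:sidon}, distinct lines share at most two points. For a Laurent polynomial $f$ in $V$, put
\[
 Q_0(f)=\int F_0(G(\phi))\,|f(\phi)|^2\,d\phi .
\]
Lemma~\ref{lem:choose} gives $\int F_0(G(\phi))\,d\phi=O(1)$. Since $|G|\le1/N$ wherever $F_0(G)\ne0$, every line $\ell$ satisfies
\begin{equation}\label{eq:line}
 Q_0(1_\ell)=O(1/N).
\end{equation}
The next lemma is a converse. Here $K_1=CK$, for an absolute constant $C$ fixed in Section~\ref{sec:summary}.

\begin{lemma}\label{lem:rigid}
Let $f$ be a nonzero integer Laurent polynomial in $V$ with $\|f\|_2^2\le K_1N$. If $|\langle f,1_\ell\rangle|\le3N/5$ for every line $\ell$, then $Q_0(f)\ge t_0/4$.
\end{lemma}

\begin{proof}
Let $P=\supp f$, so $|P|\le K_1N$. Join $p,p'\in P$ if $p-p'=s_i-s_j$ for distinct $i,j$ in one class, and let $A$ be the adjacency matrix. Points on a common line are adjacent. Lemma~\ref{lem:choose} and $\|f\|_1^2\le K_1N\|f\|_2^2$ give
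\begin{equation}\label{eq:Q0}
 Q_0(f)=(t_0+o(1))\|f\|_2^2+\kappa\langle f,Af\rangle .
\end{equation}

Let $\delta=c_2/K_1$ for a small absolute constant $c_2$. Call a line \emph{heavy} if it contains at least $\delta N$ points of $P$. Any $k$ heavy lines cover at least $k\delta N-k^2$ points of $P$. Taking $k=\lceil2K_1/\delta\rceil$ would exceed $K_1N$, so there are $O(K^2)$ heavy lines. Let $P'$ be the set of points of $P$ on two or more heavy lines. Then $|P'|=O(K^4)$. The sets $P_\ell=(P\cap\ell)\setminus P'$, for heavy $\ell$, are disjoint cliques.

Write $A=A_1+A_2+A_3$. Here $A_1$ holds the edges inside these cliques, $A_2$ holds the edges that touch $P'$, and $A_3$ holds the rest.

\emph{The cliques.} Let $\sigma_\ell$ be the sum of $f$ over $P_\ell$. The hypothesis gives $|\sigma_\ell|\le3N/5+|P'|^{1/2}\|f\|_2\le2N/3$. Integrality gives $|\sigma_\ell|\le\sum_{p\in P_\ell}f_p^2$. Therefore
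\[
 -\|f\|_2^2\le\langle f,A_1f\rangle\le\sum_\ell\sigma_\ell^2\le\tfrac23N\|f\|_2^2 .
\]
By \eqref{eq:kappa}, $\kappa\langle f,A_1f\rangle\ge-(2/3+o(1))\,t_0\|f\|_2^2$.

\emph{Edges touching $P'$.} The Frobenius norm gives $\|A_2\|\le(2|P'||P|)^{1/2}=o(N)$.

\emph{The remaining edges.} We bound codegrees, as in the K\H{o}v\'ari--S\'os--Tur\'an theorem. Fix $p\ne p''$. A common neighbor $p'$ gives
\[
 p-p'=s_i-s_j,\qquad p'-p''=s_k-s_l,\qquad p-p''=s_i+s_k-s_j-s_l .
\]
There are three cases, each using \eqref{eq:sidon}.
\begin{compactitem}
\item If $j\ne k$ and $i\ne l$, then $p-p''$ determines the multisets $\{i,k\}$ and $\{j,l\}$. This leaves at most four choices of $p'$.
\item If $j=k$, then $p-p''$ determines $i$. So $p'$ lies on the line $(p-s_i)+S_c$ through $p$, where $i\in I_c$.
\item If $i=l$, then $p-p''$ determines $j$. So $p'$ lies on the line $(p+s_j)-S_c$ through $p$, where $j\in I_c$.
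\end{compactitem}
If $pp'$ is an edge of $A_3$, the line in the last two cases is not heavy. So codegrees in $A_3$ are at most $4+2\delta N$. Bounding the row sums of $A_3^2$ gives
\[
 \|A_3\|^2\le|P|(5+2\delta N)\le3c_2N^2 .
\]
Since $|\kappa|=O(1/N)$ and $t_0\asymp1$, a small enough $c_2$ ensures $|\kappa|\,\|A_3\|\le t_0/100$.

Substituting the three estimates into \eqref{eq:Q0} gives $Q_0(f)\ge t_0\|f\|_2^2/4\ge t_0/4$.
\end{proof}

\begin{corollary}\label{cor:peel}
If $f$ has integer coefficients, $\|f\|_2^2\le K_1N$ and $Q_0(f)\le K_1/N$, then $f$ is a sum of at most $5\|f\|_2^2/N$ terms of the form $\pm1_\ell$.
\end{corollary}

\begin{proof}
While some line has $|\langle f,1_\ell\rangle|>3N/5$, subtract $\pm1_\ell$ with the matching sign. Each step lowers the squared norm by more than $N/5$, so the number of steps is at most $5\|f\|_2^2/N\le5K_1$. By \eqref{eq:line} and the triangle inequality for $Q_0^{1/2}$, the remainder has $Q_0=O(K_1^2/N)=o(1)$. It is zero by Lemma~\ref{lem:rigid}.
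\end{proof}

\subsection{Comparing the Two Minima}\label{sec:summary}

Let $f=\sum_c(g_cu_c+\bar g_cu'_c)$, where $\tilde u=(u,u')$ is a $6$-tuple of Laurent polynomials on $\Z^2\times\Z^5$. Then $F_\theta(G)|f|^2=N\,\tilde u^*J_\theta(G)\tilde u$. By Lemma~\ref{lem:choose},
\begin{equation}\label{eq:third}
 \Big|\int KF_\theta(G)|f|^2-N\int\tilde u^*KW(\theta)\tilde u\Big|\le N\cdot KN^{-1/4}\|\tilde u\|_1^2 .
\end{equation}
The right side is $o(N)$ whenever $\|\tilde u\|_1=O(K)$.

\begin{proof}[Proof of Proposition~\ref{prop:one}]
Note that $1\le\val(M)\le K$.

\emph{Upper bound.} Take a nonzero integer triple $u$ on $\Z^2$ with $Q_M(u)\le2\val(M)$, so that $\|u\|_1\le2K$. Put $f=\sum_cg_cu_c$. The first term of \eqref{eq:w} contributes $N\|u\|_2^2$. The second contributes $O(N\|u\|_2^2)$, because $|f|^2\le N^{-1}|u(\theta)|^2$ wherever $F_0(G)\ne0$. The third contributes $O(NQ_M(u))$, by \eqref{eq:third} and \eqref{eq:W}. So $\val(w)\le C_1N\val(M)$ for an absolute constant $C_1$. Set $K_1=2C_1K$.

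\emph{Lower bound.} Take a nonzero integer $f$ with $Q_w(f)\le2\val(w)\le K_1N$. For $k\in\Z^2$, let $f_k$ be the polynomial in $V$ obtained by fixing the first two exponents to $k$. The first two terms of \eqref{eq:w} give
\[
 \sum_k\|f_k\|_2^2\le K_1N,\qquad\sum_kQ_0(f_k)\le K_1/N .
\]
Applying Corollary~\ref{cor:peel} to each $f_k$, we obtain $f=\sum_c(g_cu_c+\bar g_cu'_c)$ with $\tilde u$ integral, nonzero, and $\|\tilde u\|_1\le5K_1$.

The matrix $W$ does not depend on $\phi$, so $\int\tilde u^*KW\tilde u$ is a sum of nonnegative terms, one for each monomial in $V$. For some monomial, its coefficient in $u$ or in $u'$ is a nonzero integer triple on $\Z^2$. The weights $M(\theta)$ and $M(-\theta)$ have the same value, as one sees by inverting both variables. By \eqref{eq:W}, this term is $\Omega(\val(M))$. Now \eqref{eq:third} gives $Q_w(f)=\Omega(N\val(M))$.
\end{proof}

\section{Folding into the Cyclotomic Ring}\label{sec:fold}

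\begin{proof}[Proof of Proposition~\ref{prop:fold}]
Let $\tilde w$ be a Fej\'er mean of $w$, of degree at most $\Delta=\poly(K)$ in each variable, with $|w-\tilde w|\le1$. Then $1\le\tilde w\le K$ and $\tilde w/2\le w\le2\tilde w$.

Let $B_0$ be the least power of two exceeding $8K\Delta$, and let $n=B_0^7$. Define $\pi(k)=\sum_{j=1}^7k_jB_0^{j-1}$ for $k\in\Z^7$. For a root $\zeta=e(\vartheta)$ of $X^n+1$, put $p(\zeta)=(\vartheta,B_0\vartheta,\dots,B_0^6\vartheta)$. On $R_n$ consider the form
\[
 Q(x)=\frac1n\sum_\zeta\tilde w(p(\zeta))\,|x(\zeta)|^2\ \ge\ \|x\|_2^2 .
\]

Suppose $f$ is supported in the box $[0,B_0-\Delta-1]^7$ and $x=\sum_kf_kX^{\pi(k)}$. We claim that
\begin{equation}\label{eq:fold}
 Q(x)=Q_{\tilde w}(f).
\end{equation}
Expanding the left side gives averages of $\zeta^{\pi(k)}$ with $\|k\|_\infty<B_0$. Such an average vanishes unless $n$ divides $\pi(k)$, and in this range that forces $k=0$. This proves the claim.

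Next we show that $\min_{x\ne0}Q(x)\asymp\val(\tilde w)$. Take a nonzero integer $f$ with $Q_{\tilde w}(f)\le2\val(\tilde w)\le2K$. It has at most $2K$ terms. Join two exponents if their $\ell_\infty$ distance is at most $\Delta$. The form is additive over connected components, so we may keep just one. Its diameter is at most $2K\Delta$, so a translate fits in the box, and \eqref{eq:fold} applies.

Conversely, let $x\ne0$ have $Q(x)\le2K$, so that $x$ has at most $2K$ terms. Multiplying by $X$ preserves $Q$ and shifts the exponents modulo $n$, up to signs of coefficients. Each base-$B_0$ digit of the exponents misses $\Delta$ cyclically consecutive values. As in Lemma~\ref{lem:slice}, we move these gaps to the top, from the least significant digit upward. Then $x$ has the form required in \eqref{eq:fold}, so $Q(x)\ge\val(\tilde w)$.

It remains to choose the generator. Let $a$ be the polynomial of degree less than $n$ with
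\[
 a(\zeta)=n^2\sqrt{w(p(\zeta))}\qquad\text{for every root }\zeta\text{ of }X^n+1 .
\]
Its coefficients are real because $w$ is even. Compute them numerically by the inverse Fourier transform, and let $\alpha$ have integer coefficients within $1$ of those of $a$. Then $|\alpha(\zeta)-a(\zeta)|\le n\le|a(\zeta)|/2$. Therefore, for all $x\in R_n$,
\[
 \|\alpha x\|_2^2=\frac1n\sum_\zeta|\alpha(\zeta)|^2|x(\zeta)|^2\asymp n^4Q(x).
\]
Hence $\lambda_1(\alpha)^2\asymp n^4\val(w)$.
\end{proof}

\begin{thebibliography}{dBDPW20}\small
\bibitem[Ajt98]{Ajt98} M. Ajtai. The shortest vector problem in $L_2$ is NP-hard for randomized reductions. STOC 1998.
\bibitem[AK14]{AK14} P. Austrin and S. Khot. A simple deterministic reduction for the gap minimum distance of code problem. IEEE Trans. Inf. Theory, 2014.
\bibitem[BGLR]{BGLR} V. Bhattiprolu, V. Guruswami, E. Lee and X. Ren. Inapproximability of finding sparse vectors in codes, subspaces, and lattices. arXiv, October 2024; FOCS 2025.
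\bibitem[CS96]{CS96} A. R. Calderbank and P. Shor. Good quantum error-correcting codes exist. Phys. Rev. A, 1996.
\bibitem[dBDPW20]{dBDPW20} K. de Boer, L. Ducas, A. Pellet-Mary and B. Wesolowski. Random self-reducibility of Ideal-SVP via Arakelov random walks. CRYPTO 2020.
\bibitem[FLLP26]{FLLP26} Y. Feng, J. Liu, H. Luo and Y. Pan. $\mathsf{SVP}_\infty$ is NP-hard for power-of-two cyclotomic ideals. arXiv:2611.14334.
\bibitem[HR12]{HR12} I. Haviv and O. Regev. Tensor-based hardness of the shortest vector problem to within almost polynomial factors. Theory of Computing, 2012.
\bibitem[HS26]{HS26} I. M. Hair and A. Sahai. Resolving the hardness of approximation factor for the Euclidean shortest vector problem and more. arXiv:2612.12869.
\bibitem[Kho05]{Kho05} S. Khot. Hardness of approximating the shortest vector problem in lattices. J. ACM, 2005.
\bibitem[Lan00]{Lan00} L. J. Landau. Bessel functions: monotonicity and bounds. J. London Math. Soc., 2000.
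\bibitem[LFP26a]{LFP26a} J. Liu, Y. Feng and Y. Pan. CVP is NP-complete for principal cyclotomic ideals. arXiv:2608.23828.
\bibitem[LFP26b]{LFP26b} J. Liu, Y. Feng and Y. Pan. SVP is NP-hard for some rank-2 cyclotomic modules. arXiv:2609.01469.
\bibitem[LM06]{LM06} V. Lyubashevsky and D. Micciancio. Generalized compact knapsacks are collision resistant. ICALP 2006.
\bibitem[LPR13]{LPR13} V. Lyubashevsky, C. Peikert and O. Regev. On ideal lattices and learning with errors over rings. J. ACM, 2013.
\bibitem[Mar26]{Mar26} D. E. Martin. NP-hardness of ideal lattice problems. arXiv:2609.15813.
\bibitem[Mic07]{Mic07} D. Micciancio. Generalized compact knapsacks, cyclic lattices, and efficient one-way functions. Computational Complexity, 2007.
\bibitem[PR06]{PR06} C. Peikert and A. Rosen. Efficient collision-resistant hashing from worst-case assumptions on cyclic lattices. TCC 2006.
\bibitem[PR07]{PR07} C. Peikert and A. Rosen. Lattices that admit logarithmic worst-case to average-case connection factors. STOC 2007.
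\bibitem[Wan26]{Wan26} D. Wan. Euclidean SVP is NP-hard for cyclic lattices. arXiv:2609.16711.
\end{thebibliography}

\appendix

\section{Three-Colored Equations}\label{app:color}

\begin{proof}[Proof of Lemma~\ref{lem:color}]
Write each row of $H$ as $\sum_{\ell=0}^J2^\ell H_\ell$, where the $H_\ell$ have entries in $\{0,\pm1\}$. Replace it by the equations
\[
 \langle H_\ell,z\rangle+v_\ell=2v_{\ell+1}\qquad(0\le\ell\le J),
\]
where $v_0=v_{J+1}=0$ and the other $v_\ell$ are new variables. Introduce further variables for the partial sums of each $\langle H_\ell,z\rangle$. Every equation now has at most three variables, with coefficients in $\{\pm1,\pm2\}$. The new variables are determined by $z$, and the system is solvable exactly when $Hz=0$. For an integer solution $z$, the new variables are integers of absolute value at most $\|z\|_1$. In the (YES) case $\|z\|_1\le s\le m$.

Let $\Gamma\ge1$ be at least $m^2$ times the number of new variables. Replace each original variable by $\Gamma$ copies tied by equalities, and use the first copy in the other equations. In the (YES) case there is now an integer solution of squared norm at most $2\Gamma s$. In the (NO) case every nonzero solution has support at least $\Gamma\gamma s$.

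Finally, make one copy of every variable in each color, and set the three copies equal. In each earlier equation, use color $c$ for its $c$-th variable. The lemma holds with $s_0=6\Gamma s$ and $D=3\Gamma\gamma s$. The inequalities $s_0\le D\le m_0$ follow from $\gamma\ge2$ and $\gamma s\le m$.
\end{proof}

\section{Constructing the Tags}\label{app:tags}

\begin{proof}[Proof of Lemma~\ref{lem:tags}]
Identify the variables with distinct elements of $\F_q^{10h}$. For matrices $G_1,G_2\in\F_q^{t\times10h}$, give the variable $u$ the tags $G_1u+G_2r$ for $r\in\F_q^{10h}$. It suffices that:
\begin{compactenum}[(i)]
\item for every $(u,r)\ne0$, the vector $G_1u+G_2r$ has at most $t/5$ zeros;
\item any $h$ rows of $G_2$ are linearly independent.
\end{compactenum}
For uniformly random matrices, the expected number of violations of (i) is at most $q^{20h}2^tq^{-t/5}\le2^{-2t}$. There are at most $(eqt/h)^h\le q^{2h}$ nonzero vectors of weight at most $h$ in $\F_q^t$, and each annihilates $G_2$ with probability $q^{-10h}$. So the expected total number of violations is less than $1$.

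Choose the rows of $(G_1,G_2)$ one at a time by conditional expectations. There are $q^{20h}=\poly(m_0)$ candidates for each row and polynomially many events. Each conditional probability is a binomial tail or one of $0$, $1$ and $q^{-10h}$, so this takes polynomial time.
\end{proof}

\section{The Local Limit Estimate}\label{app:llt}

\begin{proof}[Proof of Lemma~\ref{lem:llt}]
We use two bounds on Bessel functions of integer order $k$, valid for $x\ge0$:
\[
 |J_k(x)|\le x^j\quad\text{for }0\le j\le|k|,\qquad\qquad|J_k(x)|\le(1+x^2)^{-1/6}.
\]
The first follows from $|J_k(x)|\le\min(1,(x/2)^{|k|})$. For $x\ge1$, the second follows from Landau's uniform bound $|J_k(x)|\le0.79\,x^{-1/3}$ \cite{Lan00}. For $x\le1$ it follows from $0\le J_0(x)\le1-x^2/5$ and from $|J_k(x)|\le1/2$ for $k\ne0$.

Consider one class, and let $\bm\in\Z^N$ and $j=\min(\|\bm\|_1,4)$. Push the complex measure $z^{-\bm}\,dz$ forward under $z\mapsto N^{-1/2}\sum_iz_i$. At $\xi\in\R^2$, the Fourier transform of the result has absolute value $\prod_i|J_{m_i}(|\xi|/\sqrt N)|$. Apply the first bound to at most four factors and the second to the rest. For $N\ge70$ this gives
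\[
 \prod_i|J_{m_i}(|\xi|/\sqrt N)|\le N^{-j/2}|\xi|^j\Big(1+\frac{|\xi|^2}N\Big)^{-(N-4)/6}\le N^{-j/2}|\xi|^j\Big(1+\frac{|\xi|^2}{70}\Big)^{-10}.
\]
The right side has integral $O(N^{-j/2})$. By Fourier inversion, the measure has a density bounded by $O(N^{-j/2})$. Multiplying over the three independent classes proves the first claim.

For $\bm=0$, the Fourier transform converges pointwise to $e^{-|\xi|^2/4}$ and is dominated by the bound above. So the density of $\bG$ converges uniformly to a Gaussian density. For large $N$ it is therefore $\asymp1$ on the unit ball, which proves the second claim.
\end{proof}

\end{document}
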